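# A Berger list for conformal holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the completely reducible holonomy algebras of smooth conformal manifolds in every signature and every dimension $n\ge3$. In particular, we determine all irreducible ones. Besides the known candidates, these include $\mathfrak{so}(m,\mathbb C)$ for $m\ge5$, $\mathfrak g_2^{\mathbb C}$ and $\mathfrak{spin}(7,\mathbb C)$, which arise from holomorphic Einstein metrics.

## 1. Introduction

A connected conformal manifold of signature $(p,q)$, with $n=p+q\ge3$, has a canonical connection on its standard tractor bundle $\mathcal T$. Its holonomy algebra $\mathfrak h\subset\mathfrak{so}(V)$, where $V=\mathbb R^{p+1,q+1}$, is the *conformal holonomy algebra*. The problem of finding the analogue of Berger's list is discussed in [Al, ADL, Li].

### Previous results

- The Riemannian case is due to Armstrong [Ar1] and Armstrong–Leitner [AL]. For Einstein metrics of other signatures see [Ar2, Le].
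- In Lorentzian signature, an irreducible $\mathfrak h$ is $\mathfrak{so}(2,n)$ or $\mathfrak{su}(1,n/2)$ [DL, ADL].
- Alt [Al] assumed that the holonomy is irreducible and transitive on the Möbius sphere. He obtained seven candidates: $SO_0(r,s)$, $SU(r,s)$, $Sp(r,s)$, $Sp(1)Sp(r,s)$, $Spin_0(1,8)$, $Spin_0(3,4)$ and $G_{2(2)}$.
- Leistner [Le] proved that $\mathfrak h$ is a Berger algebra for conformal C-spaces.
- Čap, Gover, Graham and Hammerl [CGGH] identified the infinitesimal conformal holonomy with the infinitesimal ambient holonomy, truncated when $n$ is even. They deduced that $\mathfrak h$ is a metric holonomy algebra for *real-analytic* structures of *odd* dimension. With [LN, GW], this realises $\mathfrak g_{2(2)}$.

Alt, Di Scala and Leistner [ADL] surmised that, apart from $SO_0(p+1,q+1)$, no irreducible isotropy representation of a symmetric space is a conformal holonomy representation.

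### New results

A *Weyl tensor* on $V$ is an algebraic curvature tensor with zero Ricci contraction. For a subalgebra $\mathfrak h\subset\mathfrak{so}(V)$, let $\mathfrak h^W$ be the span of the images of all Weyl tensors $\Lambda^2V\to\mathfrak h$. It is an ideal of $\mathfrak h$.

**Theorem A.** Every conformal holonomy algebra satisfies $\mathfrak h=\mathfrak h^W$. In particular, it is a Berger algebra.

**Theorem B.** Let $V$ be indefinite of dimension at least $5$, and let $\mathfrak h\subset\mathfrak{so}(V)$ act completely reducibly. Then $\mathfrak h$ is the holonomy algebra of a smooth conformal manifold if and only if
$$V=V_0\perp V_1\perp\dots\perp V_k,\qquad \mathfrak h=\mathfrak h_1\oplus\dots\oplus\mathfrak h_k\qquad(k\ge0),$$
where each $\mathfrak h_i\subset\mathfrak{so}(V_i)$ appears, up to the sign of the metric, in the following table.

| Real type | Complex type | Range |
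|---|---|---|
| $\mathfrak{so}(r,s)$ | $\mathfrak{so}(m,\mathbb C)\subset\mathfrak{so}(m,m)$ | $m=r+s\ge5$ |
| $\mathfrak{su}(r,s)\subset\mathfrak{so}(2r,2s)$, $\ \mathfrak{sl}(m,\mathbb R)\subset\mathfrak{so}(m,m)$ | $\mathfrak{sl}(m,\mathbb C)\subset\mathfrak{so}(2m,2m)$ | $m=r+s\ge3$ |
| $\mathfrak{sp}(r,s)\subset\mathfrak{so}(4r,4s)$, $\ \mathfrak{sp}(2m,\mathbb R)\subset\mathfrak{so}(2m,2m)$ | $\mathfrak{sp}(2m,\mathbb C)\subset\mathfrak{so}(4m,4m)$ | $m=r+s\ge2$ |
| $\mathfrak g_2\subset\mathfrak{so}(7)$, $\ \mathfrak g_{2(2)}\subset\mathfrak{so}(3,4)$ | $\mathfrak g_2^{\mathbb C}\subset\mathfrak{so}(7,7)$ | |
| $\mathfrak{spin}(7)\subset\mathfrak{so}(8)$, $\ \mathfrak{spin}(3,4)\subset\mathfrak{so}(4,4)$ | $\mathfrak{spin}(7,\mathbb C)\subset\mathfrak{so}(8,8)$ | |

Here $\mathfrak{sl}(m,\cdot)$ and $\mathfrak{sp}(2m,\cdot)$ act on the standard module plus its dual. Every such $\mathfrak h$ is realised by a real-analytic conformal structure.

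**Corollary C.** The irreducible conformal holonomy algebras are exactly the following, where $r,s\ge1$:
$$\mathfrak{so}(r,s)\ (r+s\ge5),\quad \mathfrak{su}(r,s)\ (r+s\ge3),\quad \mathfrak{sp}(r,s),\quad \mathfrak g_{2(2)},\quad \mathfrak{spin}(3,4),$$
$$\mathfrak{so}(m,\mathbb C)\ (m\ge5),\quad \mathfrak g_2^{\mathbb C},\quad \mathfrak{spin}(7,\mathbb C).$$

Thus $Sp(1)Sp(r,s)$ and $Spin_0(1,8)$ do not occur. Nor do $PSU(2,1)$ and $PSp(2,1)$, which [ADL] left open for smooth structures.

The surmise of [ADL] is false, because $SO(m,\mathbb C)$ is the isotropy group of $SO(m+1,\mathbb C)/SO(m,\mathbb C)$. This is the only family of counterexamples. Indeed, the other proper subalgebras on the list admit only Ricci-flat curvature tensors, and irreducible symmetric spaces are not Ricci-flat [ADL].

The new holonomies have a simple geometric description.

**Theorem D.** Let $d\ge2$.

1. Let $\gamma$ be a holomorphic Riemannian metric on a complex $d$-manifold, with $\mathrm{Ric}(\gamma)=(d-1)\gamma$. Then $[\operatorname{Im}\gamma]$ has the same holonomy as the holomorphic cone $dr^2+r^2\gamma$, a subgroup of $O(d+1,\mathbb C)$.
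2. Conversely, every conformal structure of signature $(d,d)$ with holonomy in $O(d+1,\mathbb C)$ has this form outside a possibly empty null hypersurface.
3. There are compact conformal manifolds with full holonomy group $G_2^{\mathbb C}$, and with full holonomy group $SO(m,\mathbb C)$ for $m=7$ and each $m\ge9$.

The guiding idea comes from Hammerl and Sagerschnig [HS]: a holonomy reduction is a parallel tractor, which exhibits the conformal structure as a Fefferman-type construction over a simpler geometry. Theorem D carries this out for a parallel *symmetric* complex structure. In §6 we deform the simpler geometry to obtain exact holonomy.

For $n\neq4$, Theorem A follows quickly from a formula of Gover and Peterson [GP], which also underlies [CGGH]. Dimension four needs a different argument. We do not classify algebras that fail to be completely reducible, although Theorem A applies to them.

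## 2. Preliminaries

When dealing with holonomy algebras we may assume that $M$ is simply connected. Then $\mathfrak h$-invariant tensors and subspaces correspond to parallel ones. We identify $\Lambda^2V=\mathfrak{so}(V)$ by $(u\wedge v)w=\langle u,w\rangle v-\langle v,w\rangle u$.

A metric $g$ in the conformal class splits $\mathcal T=\mathbb RX\oplus TM\oplus\mathbb RY$, with $X,Y$ null and $\langle X,Y\rangle=1$ [BEG]. Write $Z_a$ for the inclusion of $TM$ and $P$ for the Schouten tensor. Then
$$\nabla_aX=Z_a,\qquad \nabla_aZ_b=-P_{ab}X-g_{ab}Y,\qquad \nabla_aY=P_a{}^bZ_b. \tag{1}$$
The curvature is
$$\Omega_{ab}=\tfrac12C_{ab}{}^{cd}Z_c\wedge Z_d+A_{ab}{}^c\,X\wedge Z_c. \tag{2}$$
Here $C$ is the Weyl tensor of $g$, and $A_{abc}=\nabla_aP_{bc}-\nabla_bP_{ac}$ is trace-free with $A_{[abc]}=0$. With these conventions,
$$\nabla^cC_{abcd}=-(n-3)A_{abd}. \tag{3}$$

A *cone* is a pseudo-Riemannian manifold with a vector field $X$ such that $\nabla X=\mathrm{Id}$. Its curvature satisfies $R(X,\cdot)=0$ and $\nabla_XR=-2R$.

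The next lemma uses an elementary form of the comparison with the flat model in [CGH].

**Lemma 1.**

(a) Let $U\neq0$ be a parallel section, and $S\notin\mathbb C\,\mathrm{Id}$ a parallel symmetric endomorphism, of $\mathcal T_{\mathbb C}$. Then $\langle U,X\rangle$ and $\langle SX,X\rangle$ are each nonzero on a dense open set.

(b) Suppose that a tractor connection, or the Levi-Civita connection of a cone, reduces to a connected group $G$ with simple Lie algebra $\mathfrak g$. Let $v\mapsto\mathfrak s(v)\subset\mathfrak g$ be a $G$-equivariant family of subspaces, invariant under rescaling $v$. If $0\neq\mathfrak s(X_y)\subset\mathfrak h_y$ for all $y$ near $x$, then $\mathfrak h=\mathfrak g$.

*Proof.* Trivialise the bundle near $x$ by radial parallel transport. Parallel objects, including $\mathfrak h$, become constant. By (1), the map $(t,y)\mapsto tX_y$ is a local diffeomorphism at $(1,x)$ onto the null cone of $V$. On a cone, $y\mapsto X_y$ is a local diffeomorphism at $x$ into $V$.

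An open piece of the real null cone is Zariski dense in the complex null cone, which is an irreducible quadric. This gives (a).

In (b) we obtain $\mathrm{Ad}(a)\mathfrak s(X_x)\subset\mathfrak h$ for $a$ near $1$, and hence for all $a\in G$ by analyticity. These subspaces span a nonzero ideal of $\mathfrak g$. ∎

**Lemma 2.** Let $S$ be as in Lemma 1(a). At each point of a dense open set there is a Weyl tensor on $\mathcal T_{\mathbb C}$ that annihilates $X$ and $SX$ and has the same image as $\Omega$.

*Proof.* Where $\langle SX,X\rangle\ne0$, the space $E=\{X,SX\}^\perp$ is nondegenerate and maps isometrically onto $X^\perp/X=T_{\mathbb C}M$. Each $\Omega_{ab}$ kills $X$ and commutes with $S$, so it kills $SX$. By (2) it acts on $E$ as $C_{ab}$. Take $C$ on $E$, extended by zero. ∎

## 3. Proof of Theorem A

The operation $\mathfrak h\mapsto\mathfrak h^W$ is monotone and idempotent, and it commutes with complexification. The ideal $\mathfrak h^W$ defines a parallel subbundle. By the Ambrose–Singer theorem, it is enough to show that $\Omega$ takes values in $\mathfrak h^W$ on a dense set.

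### 3.1. The case $n\ne4$

Equations (1)–(3) give
$$\nabla^a\Omega_{ab}=\tfrac{4-n}2A^{cd}{}_b\,Z_c\wedge Z_d+B_b{}^d\,X\wedge Z_d,$$
where $B_{bd}=\nabla^aA_{abd}-P^{ac}C_{abcd}$ is the Bach tensor, which is symmetric and trace-free. Following [GP], define
$$W(X,\cdot)=0,\qquad W(Z_a,Z_b)=\Omega_{ab},\qquad W(Y,Z_b)=\tfrac1{4-n}\nabla^a\Omega_{ab}. \tag{4}$$
All these values lie in $\mathfrak h$. The 4-tensor $\langle W(\cdot,\cdot)\cdot,\cdot\rangle$ vanishes whenever an argument is $X$. Its other components are
$$W_{abcd}=C_{abcd},\qquad W_{abYd}=W_{Ydab}=A_{abd},\qquad W_{YbYd}=\tfrac1{4-n}B_{bd}.$$
So $W$ is pair-symmetric and trace-free, and its totally skew part vanishes. It is a Weyl tensor whose image contains that of $\Omega$.

### 3.2. The case $n=4$

Complexify throughout. If $\mathfrak h$ commutes with a non-scalar symmetric endomorphism, Lemma 2 applies. Assume from now on that it does not. In particular, there is no proper nondegenerate invariant subspace.

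The only irreducible subalgebra of $\mathfrak{so}(6,\mathbb C)$ is $\mathfrak{so}(6,\mathbb C)$ itself, since all other irreducible six-dimensional representations are symplectic or not self-dual. It satisfies the theorem. We may therefore choose a minimal invariant subspace $N$ that is totally null.

**Case $\dim N\le2$.** By Lemma 1(a), locally on a dense open set we can choose a section $Y$ of $N$ with $\langle X,Y\rangle=1$. Split $\mathcal T$ using this $Y$. Formula (2) persists, with $A_{abc}$ changed by a term $C_{abdc}\Upsilon^d$, which preserves its algebraic symmetries. We have
$$A_{ab}{}^cZ_c=\Omega_{ab}Y\in N\cap X^\perp .$$
If $\dim N=1$, then $A=0$, and $C$ is the required Weyl tensor.

If $\dim N=2$, write $N\cap X^\perp=\mathbb Ck$, so that $A_{abc}=\alpha_{ab}k_c$. The symmetries of $A$ give $\alpha\wedge k=0$ and $\alpha(k)=0$. The stabiliser of $\mathbb Ck$ in $\mathfrak{so}(4,\mathbb C)=\Lambda^+\oplus\Lambda^-$ is a sum of Borel subalgebras $\mathfrak b^\pm$. Their nilradicals are the lines $\mathfrak n^\pm=(\mathfrak b^\pm)^\perp\subset\Lambda^\pm$, and
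$$\alpha\in k\wedge k^\perp=\mathfrak n^+\oplus\mathfrak n^- .$$

Since $\Omega$ preserves $N$, the symmetric operator $C^\pm$ has image in $\mathfrak b^\pm$, and hence kills $\mathfrak n^\pm$. Being trace-free, it maps $\mathfrak b^\pm$ into $\mathfrak n^\pm$. If it kills $\mathfrak b^\pm$, its image lies in $\mathfrak n^\pm$. In either case, $C^\pm\neq0$ implies $\mathfrak n^\pm\subset\operatorname{im}C^\pm$. On an open set where $C^\pm=0$, (3) gives $\alpha^\pm=0$. So on a dense set $\alpha=C(\beta)$ for some $\beta$.

Put $\eta=X\wedge k$ and $s=\langle\alpha,\beta\rangle$. Then $\alpha+s\eta=\Omega(\beta)\in\mathfrak h$. The symmetric operator
$$W(\xi)=C(\xi)+\langle\alpha,\xi\rangle\eta+\langle\eta,\xi\rangle(\alpha+s\eta)$$
on $\Lambda^2\mathcal T$ extends $\Omega$ and has values in $\mathfrak h$. It satisfies the Bianchi identity because $\alpha\wedge\eta=\eta\wedge\eta=0$. It is trace-free because $\alpha\eta=\eta\alpha=\eta^2=0$.

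**Case $\dim N=3$.** Choose a null complement $E\cong N^*$. Then $\mathfrak h\subset\mathfrak{gl}(E)\ltimes\Lambda^2N$. Its projection $\mathfrak h_0$ is irreducible, so it is $\mathfrak{so}(3)$, $\mathfrak{co}(3)$, $\mathfrak{sl}(3)$ or $\mathfrak{gl}(3)$. The first is excluded, since $\mathfrak h$ would fix a nonzero element of $S^2N$.

The semisimple part of $\mathfrak h_0$ acts irreducibly on $\Lambda^2N$. So either $\mathfrak h=\mathfrak h_0\ltimes\Lambda^2N$, or $\mathfrak h\cap\Lambda^2N=0$ and, by conjugacy of Levi factors, we may take $\mathfrak h=\mathfrak h_0$.

If $\mathfrak h_0=\mathfrak{sl}(3)$, the Calabi–Yau curvature tensors give $\mathfrak{sl}(3)\subset\mathfrak h^W$. As $\mathfrak h^W$ is an ideal, it equals $\mathfrak h$.

Next suppose $\mathfrak h\supset\mathfrak{co}(E,q)\ltimes\Lambda^2N$ for an inner product $q$ on $E$. For $0\neq F\in\mathfrak{so}(E,q)$ put
$$\rho(u,v)=2q(Fu,v)\,\mathrm{Id}+Fu\wedge_q v+u\wedge_q Fv\in\mathfrak{co}(E,q).$$
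The cyclic sum of $\rho(u,v)w$ vanishes. Hence
$$W(u,v,w,\nu)=\langle\rho(u,v)w,\nu\rangle\qquad(u,v,w\in E,\ \nu\in N)$$
defines an $\mathfrak h$-valued curvature tensor, with components of other types set to zero. Its Ricci tensor lies in $S^2E^*$ and depends linearly and $SO(q)$-equivariantly on $F$, so it vanishes. Some $\rho(u,v)$ has nonzero scalar part and nonzero trace-free part. The ideal $\mathfrak h^W$ therefore projects onto $\mathfrak h_0$, contains $\Lambda^2N$, and equals $\mathfrak h$.

It remains to exclude $\mathfrak h=\mathfrak{co}(3)$ and $\mathfrak h=\mathfrak{gl}(3)$. We argue as for unitary holonomy [Lt]. The central element $K=\mathrm{Id}_E-\mathrm{Id}_N\in\mathfrak h$ is parallel. Write $KX=\lambda X+k^aZ_a$. From $\Omega_{ab}KX=0$ we get $C_{abcd}k^d=0$ and $A_{abc}k^c=0$. Taking the divergence of the first equation and using (3) gives $C_{abcd}\nabla^ck^d=0$. Since $KZ_c=\nabla_c(KX)$, it follows that
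$$\operatorname{tr}(\Omega_{ab}K)=C_{abdc}\nabla^ck^d-A_{abc}k^c=0 .$$
By Ambrose–Singer, $\operatorname{tr}(\xi K)=0$ for all $\xi\in\mathfrak h$. This fails for $\xi=K$. ∎

## 4. Necessity in Theorem B

We use the algebraic form of the Riemannian holonomy classification of Berger, Simons and Alekseevskii [Si; Sa, Ch. 10]:

> If $\mathfrak k\subset\mathfrak{so}(\ell,\mathbb R)$ satisfies $\mathfrak k=\mathfrak k^W$, then its representation is an orthogonal product of a trivial one and of the standard representations of $\mathfrak{so}(m)$ ($m\ge4$), $\mathfrak{su}(m)$ ($m\ge2$), $\mathfrak{sp}(m)$ ($m\ge2$), $\mathfrak g_2$ and $\mathfrak{spin}(7)$.

Let $\mathfrak h$ be a completely reducible conformal holonomy algebra, and let $\mathfrak a$ be the algebraic hull of $\mathfrak h_{\mathbb C}$. The corresponding algebraic group is reductive. After conjugation, $\mathfrak a=\mathfrak k_{\mathbb C}$ with $\mathfrak k\subset\mathfrak{so}(n+2,\mathbb R)$. By the quoted result, $\mathfrak k^W$ is semisimple. Theorem A and Chevalley's identity $[\mathfrak a,\mathfrak a]=[\mathfrak h_{\mathbb C},\mathfrak h_{\mathbb C}]$ give
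$$\mathfrak h_{\mathbb C}=\mathfrak h_{\mathbb C}^W\subset(\mathfrak k^W)_{\mathbb C}\subset[\mathfrak a,\mathfrak a]\subset\mathfrak h_{\mathbb C}.$$
So $\mathfrak h_{\mathbb C}$ is the complexification of a product as above.

Suppose that a nontrivial factor acts on a four-dimensional summand $U$. Apply Lemma 2 to the orthogonal projection $S$ onto $U$. The resulting Weyl tensor has values preserving $U$. By the Bianchi identity, it is the sum of Weyl tensors on $U$ and on $U^\perp$. The first annihilates the non-null vector $SX\in U$. It thus lives on a three-dimensional space and vanishes. Hence $\Omega|_U=0$ everywhere, contradicting Ambrose–Singer. This excludes $\mathfrak{so}(4)$ and $\mathfrak{su}(2)$.

Complex conjugation permutes the remaining simple factors and their summands. A pair of interchanged factors gives an entry of complex type.

A fixed factor gives a real form. By Mostow's theorem it is preserved by a Cartan involution of $\mathfrak{so}(V_i)$. It is therefore of the form
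$$\mathfrak k^+\oplus i\mathfrak k^-\quad\text{acting on}\quad U^+\oplus iU^-. \tag{5}$$
Here $K\subset SO(U)$ is now the compact form of this factor, and the signs denote eigenspaces of an element $\theta$ of the normaliser of $K$ in $O(U)$, with $\theta^2=1$. The standard list of these elements up to conjugacy is:

| $K$ | Normaliser | $\theta$ |
|---|---|---|
| $SO(m)$ | $O(m)$ | $\mathrm{diag}(\pm1)$ |
| $SU(m)$ | $U(m)\rtimes\mathbb Z_2$ | $\mathrm{diag}(\pm1)$; complex conjugation |
| $Sp(m)$ | $Sp(m)Sp(1)$ | $\mathrm{diag}(\pm1)$; $v\mapsto ivi^{-1}$ |
| $G_2$ | $G_2\times\{\pm1\}$ | $\pm1$; $\pm\mathrm{diag}(1_3,-1_4)$ |
| $Spin(7)$ | $Spin(7)$ | $\pm1$; $\mathrm{diag}(1_4,-1_4)$ |

These give exactly the entries of real type. ∎

## 5. Realisation by cones

In a cone $\mathcal C$ of dimension $n+2$, let $Q$ be the hypersurface on which $X$ is null and nonzero. A *slice* is a hypersurface $M\subset Q$ transverse to $X$. It inherits a nondegenerate metric $g$. Parts (a) and (b) of the next lemma are known [CG, GP].

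**Lemma 3.** Suppose that $\mathrm{Ric}$ vanishes along $Q$.

(a) The bundle $T\mathcal C|_M$, with the Levi-Civita connection, is the tractor bundle of $[g]$.

(b) If $\mathcal C$ is Ricci-flat and $n\ne4$, all values of $R$ along $M$ lie in the conformal holonomy algebra.

(c) Suppose that $S$ is a parallel symmetric endomorphism with $\langle SX,X\rangle\neq0$ at $x\in M$. Then suitable small neighbourhoods of $x$ in $M$ and in $\mathcal C$ have the same holonomy.

*Proof.* (a) The Gauss–Weingarten equations have the form (1) for some symmetric tensor $P$. Since $R(X,\cdot)=0$, the Ricci condition says that $R$ restricted to $TM$ is trace-free. By the Gauss equation, $P$ is then the Schouten tensor.

(b) The divergence of $R$ vanishes. Expand it using (1), $\nabla_XR=-2R$ and $(\nabla_YR)(X,\cdot)=-R(Y,\cdot)$. The result is $\nabla^a\Omega_{ab}+(n-4)R(Y,Z_b)=0$. So $R$ is the tensor (4).

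(c) The fields $X$ and $SX$ commute, span a complement to $TM$, and insert trivially into $R$. The connection is therefore locally pulled back from $M$ along their flows. ∎

### 5.1. The symplectic family

**Proposition 4.** Let $\mathfrak g\subset\mathfrak{so}(V)$ be $\mathfrak{sp}(r,s)$ or $\mathfrak{sp}(2m,\mathbb R)$, with $m=r+s\ge2$. There is an analytic Ricci-flat cone with holonomy $\mathfrak g$ and a point at which $X\neq0$ has any prescribed causal type occurring in $V$. In the null case, a slice has conformal holonomy $\mathfrak g$.

*Proof.* Write $V=\mathbb A^m$ with its Hermitian form, where $\mathbb A$ denotes the quaternions ($\epsilon=1$) or the split quaternions ($\epsilon=-1$). Scalars act through $I_0=1,I_1,I_2,I_3=I_1I_2$. Put $\epsilon_0=\epsilon_1=1$ and $\epsilon_2=\epsilon_3=\epsilon$, so that $I_\alpha^2=-\epsilon_\alpha$ for $\alpha\ge1$.

Choose an $\mathbb A$-basis $e_1,\dots,e_m$ with $e_1$ of the prescribed type. Put $V'=\mathbb Ae_0\perp V$, with $e_0$ a unit vector. Let $T$ be the skew $\mathbb A$-linear endomorphism of $V'$ whose skew-Hermitian form has nonzero entries
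$$t_{10}=-t_{01}=1,\qquad t_{jj}=i\quad(j\ge2).$$
Then $Te_1=e_0$.

Near $x=e_1$, form the hyperkähler or hypersymplectic quotient [HKLR, Hi]
$$\mathcal C=\{x:\langle I_\alpha Tx,x\rangle=0,\ \alpha=1,2,3\}/\exp(\mathbb RT).$$
Its tangent space is $H_x=(\mathbb A\,Tx)^\perp$, and the $I_\alpha$ are parallel. So its holonomy lies in $\mathfrak g$, and it is Ricci-flat. The position vector is horizontal and descends to a field $X$ with $\nabla X=\mathrm{Id}$.

Let $B=\mathrm{pr}_{H_x}T|_{H_x}$. Its kernel contains $\mathbb AX$. Equality holds at $e_1$, and hence nearby. Thus $\operatorname{im}B=(\mathbb AX)^\perp$. Put
$$\pi(a,b)=\sum_{\alpha=0}^3\epsilon_\alpha I_\alpha a\wedge I_\alpha b .$$
The second fundamental forms of the level set are proportional to $\langle I_\alpha B\cdot,\cdot\rangle$, and the O'Neill tensor is proportional to $\langle B\cdot,\cdot\rangle$. The Gauss and O'Neill formulas give
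$$R(u,v)=-\frac{\pi(Bu,Bv)+2\langle Bu,v\rangle B}{\langle Tx,Tx\rangle}.$$

Take a symplectic basis $u_j,v_j$ ($1\le j\le \ell$) for $\langle B\cdot,\cdot\rangle$ modulo its kernel. Then $B=\sum Bu_j\wedge Bv_j$, so
$$\sum_j R(u_j,v_j)=-\frac{(4+2\ell)B}{\langle Tx,Tx\rangle}.$$
Consequently the image of $R$ contains $B$, and therefore contains
$$\mathfrak s(X)=\operatorname{span}\{\pi(a,b):a,b\perp\mathbb AX\}.$$
This space is nonzero. Indeed, $(\mathbb AX)^\perp$ is free of rank $m-1$, and for a basis vector $a$ of it,
$$\pi(a,I_1a)=2a\wedge I_1a-2\epsilon I_2a\wedge I_3a\neq0.$$
Lemma 1(b) shows that the cone has holonomy $\mathfrak g$. A slice has dimension $4m-2\ge6$, so Lemmas 3(b) and 1(b) give the same for the slice. ∎

### 5.2. Cones for all entries

**Proposition 5.** For each entry $\mathfrak g\subset\mathfrak{so}(V)$ of the table in Theorem B, and each sign of non-null vectors in $V$, there is an analytic Ricci-flat cone with holonomy $\mathfrak g$ and with $\langle X,X\rangle$ of that sign.

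*Proof.* **Riemannian cones.** Proposition 4 covers the symplectic family. For the other compact forms we use the cones over the following Einstein manifolds.

- $\mathfrak{so}(m)$: the Einstein product $S^2\times S^{m-3}$. For $u,v$ tangent to different factors, the cone curvature $R(u,v)$ is a nonzero multiple of $u\wedge v$. These elements generate the stabiliser $\mathfrak{so}(m-1)$ of $X$. Lemma 1(b) gives holonomy $\mathfrak{so}(m)$.
- $\mathfrak{su}(m)$: the Sasaki–Einstein circle bundle over $\mathbb{CP}^1\times\mathbb{CP}^{m-2}$. The cone curvature is the curvature of this product minus the tensor of constant holomorphic sectional curvature $4$. Mixed pairs give the elements $u\wedge v+Iu\wedge Iv$, which generate $\mathfrak{su}(m-1)$. Lemma 1(b) applies again.
- $\mathfrak g_2$ and $\mathfrak{spin}(7)$: the normal homogeneous space $SU(3)/T^2$ and the isotropy irreducible space $SO(5)/SO(3)$. Their cones have these holonomies by [Br1].

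**Other real forms.** We use Wick rotation; compare [ACL, §2]. For the four groups just considered, every class $\theta\neq-1$ listed in §4 is the differential of an isometric involution of the cone at a fixed point:

- For $SO(m)$, use products of reflections of the spheres.
- For $SU(m)$, use diagonal sign changes and complex conjugation on the projective spaces, lifted so as to fix a point.
- For $G_2$, use conjugation by $\mathrm{diag}(1,-1,-1)$ and complex conjugation. Their $(-1)$-eigenspaces have dimensions $4$ and $3$.
- For $Spin(7)$, use a rotation by $\pi$ in the isotropy group. Its $(-1)$-eigenspace has dimension $4$.

In normal coordinates the involution is linear. Extend the metric and $X$ holomorphically and restrict them to $U^+\oplus iU^-$. Invariance under $\theta$ makes both restrictions real. We obtain a Ricci-flat cone with $\langle X,X\rangle>0$.

An analytic holonomy algebra is spanned by the covariant derivatives of the curvature at one point. So the complexified holonomy is unchanged, and the new cone has holonomy (5). For the negative sign, apply this construction to $V$ with its metric negated, and negate the resulting metric.

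**Complex type.** Let $h$ be the holomorphic extension of a Riemannian cone with holonomy $\mathfrak k$. The metric $\operatorname{Re}(\lambda h)$, for $\lambda\in\mathbb C^*$, is a Ricci-flat cone whose connection is that of $h$. Its curvature derivatives are complex multilinear, so its holonomy is $\mathfrak k_{\mathbb C}$ [ACL, §2]. The value of $\lambda h(X,X)$ at the base point can be any nonzero complex number. ∎

### 5.3. Products

Let $\mathfrak h$ be as in Theorem B. Split $V_0$ into non-null lines, regarded as flat cones.

Suppose that there are at least two summands. Since $V$ is indefinite, we can choose a sign occurring in each summand so that both signs are used. Take the corresponding cones, and rescale them so that $\sum\langle X_i,X_i\rangle=0$ at the base points. Their product is a Ricci-flat cone with holonomy $\mathfrak h$; such products were used in [GL]. Apply Lemma 3(a),(c), with $S$ the projection onto one factor. A slice then has conformal holonomy $\mathfrak h$.

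For a single summand of complex type, arrange $\lambda h(X,X)=i$ at the base point. Then apply Lemma 3(a),(c), with $S$ the complex structure.

Together with Proposition 4, this leaves only a single indefinite summand
$$\mathfrak g=\mathfrak{so}(r,s),\quad\mathfrak{su}(r,s),\quad\mathfrak{sl}(m,\mathbb R),\quad\mathfrak g_{2(2)},\quad\mathfrak{spin}(3,4).$$

## 6. Realisation by Fefferman-type constructions

Let $G$ be the connected group corresponding to one of these five simple algebras. Each case has a freely deformable *datum*, with a model on a compact homogeneous space $Z$ of $G$.

For $\mathfrak{so}(r,s)$, the datum is the conformal structure itself.

For $\mathfrak g_{2(2)}$ and $\mathfrak{spin}(3,4)$, it is an oriented generic distribution, of rank $2$ on $S^2\times S^3$ or of rank $3$ on $S^3\times S^3$. These induce the conformal structures of Nurowski and Bryant [N, Br2]. By [HS, §3], the normal conformal Cartan connection is the extension of the normal $\mathfrak g$-valued Cartan connection of the distribution.

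For $\mathfrak{su}(r,s)$ and $\mathfrak{sl}(m,\mathbb R)$, write $V=\mathbb A^m$ with $\mathbb A=\mathbb C$ or $\mathbb R\oplus\mathbb R$. The datum is a hypersurface $\{\varrho=0\}$ in $\mathbb{AP}^{m-1}$. Here $\varrho(\lambda z)=\lambda\bar\lambda\varrho(z)$, and $\varrho$ is close to $\varrho_0=\langle z,z\rangle$. The Kähler or para-Kähler metric with potential $\varrho$ is a cone with $\langle X,X\rangle=\varrho$.

Put $D(\varrho)=\det(\partial\bar\partial\varrho)/\det(\partial\bar\partial\varrho_0)$. Fefferman's identities [F] are formal, so they hold for both algebras $\mathbb A$. In homogeneous form they read
$$D(f\varrho)=f^mD(\varrho)+O(\varrho),$$
$$D(\varrho+\psi\varrho^j)=D(\varrho)\bigl(1+j(m+1-j)\psi\varrho^{j-1}\bigr)+O(\varrho^j)\qquad(j\ge2),$$
for $f,\psi$ of the appropriate homogeneities. Since $m\ge3$, three successive corrections achieve $D=1+O(\varrho^3)$. They change nothing where $\varrho=\varrho_0$. The Ricci form, a multiple of $\partial\bar\partial\log D$, then vanishes along $Q$, and $dz^1\wedge\dots\wedge dz^m$ is parallel along $Q$. By Lemma 3(a), the tractor connection of $Q/\mathbb R_+$ reduces to $G$.

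All five constructions have the following two properties.

**(i)** The construction and its reduction to $G$ are local in the datum and $G$-equivariant. The model gives the trivial connection with fibre $V$.

**(ii)** There are arbitrarily small perturbations of the model, supported arbitrarily near a point $o\in Z$, that are not conformally flat.

To prove (ii), note that conformal flatness makes the datum locally equivalent to the model. For distributions this holds because the two Cartan curvatures agree. For hypersurfaces, $X$ written in a parallel frame induces a CR or para-CR equivalence with the quadric.

A generic finite jet is not equivalent to the model, by Poincaré's count. Conformal structures and the two kinds of distribution depend on $\frac{n(n+1)}2-1$, $6$ and $9$ functions, whereas diffeomorphisms depend on $n$, $5$ and $6$. Hypersurfaces depend on a function of $2m-3$ variables, whereas equivalences depend on functions of $m-1<2m-3$ variables. Multiplying a small generic change of jet by a cut-off function proves (ii).

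**Gluing.** Let $\ell=\dim\mathfrak g$. Choose $a_1,\dots,a_\ell\in G$ with the points $a_jo$ distinct. Choose a closed ball $B$ about $o$ whose translates $a_jB$ are disjoint, and make a perturbation as in (ii) inside $B$. Transport a nonzero curvature value, over $B$, to the unperturbed region. In the model trivialisation this gives $0\neq\xi\in\mathfrak g$.

Since $\mathfrak g$ is simple, $\mathrm{Ad}(G)\xi$ spans $\mathfrak g$. By analyticity, the tuples $(a_j)$ for which the $\mathrm{Ad}(a_j)\xi$ form a basis are dense in $G^\ell$. Move the $a_j$ slightly to such a tuple, keeping the balls disjoint, and insert the translated perturbation in each $a_jB$.

The unperturbed region is connected, since $\dim Z\ge3$, and it carries the model's trivial connection. So the holonomy algebra contains every $\mathrm{Ad}(a_j)\xi$. By (i), it equals $\mathfrak g$.

Linear independence of finitely many transported curvature values is an open condition on the datum in a $C^k$ topology. We may therefore replace the datum by a real-analytic approximation. This completes the proof of Theorem B. Corollary C follows by selecting the indefinite irreducible entries. ∎

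## 7. Proof of Theorem D

**(1)** Let $r$ range over a small disc about $r_0=e^{-i\pi/4}$. The real part of $dr^2+r^2\gamma$ is a Ricci-flat cone with $\langle X,X\rangle=\operatorname{Re}r^2$. The submanifold $r=r_0$ is a slice, with metric $\operatorname{Re}(-i\gamma)=\operatorname{Im}\gamma$. The curvature annihilates the disc directions, so the connection is pulled back from this slice. Now apply Lemma 3(a).

**(2)** The reduction gives a parallel symmetric endomorphism $J$ of $\mathcal T$ with $J^2=-1$. Put $\sigma=\langle JX,X\rangle$. By (1),
$$\nabla_a\sigma=2\langle JX,Z_a\rangle .$$
The vector $JX$ is null and is not a multiple of $X$. At a zero of $\sigma$ it lies in $X^\perp$, so $d\sigma$ is nonzero and null there. Thus $\{\sigma=0\}$ is a null hypersurface or is empty.

On each component of the complement, choose the sign of $J$ and the metric $g$ so that $\sigma=1$. Then $JX\perp Z_a$, which forces $JX=Y$. Differentiating gives
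$$JZ_a=P_a{}^bZ_b .$$
So $J$ preserves $TM$ and restricts there to $P$. It follows that $P^2=-1$ and $\nabla P=0$. (Such metrics appear in the study of parallel Ricci tensors in [BB].)

Hence $P$ is an integrable complex structure. The parallel complex bilinear form $\gamma=g(P\cdot,\cdot)+ig$ is a holomorphic metric with $\operatorname{Im}\gamma=g$. Since $\operatorname{tr}P=0$,
$$2\operatorname{Re}\mathrm{Ric}(\gamma)=\mathrm{Ric}(g)=(2d-2)\,g(P\cdot,\cdot)=2(d-1)\operatorname{Re}\gamma .$$
Therefore $\mathrm{Ric}(\gamma)=(d-1)\gamma$.

**(3)** A left-invariant Einstein metric on a compact semisimple group $K$ extends to a left-invariant holomorphic Einstein metric on $K_{\mathbb C}$. It descends to $\Gamma\backslash K_{\mathbb C}$ for a cocompact lattice $\Gamma$, which exists by [Bo]. By (1), the resulting compact conformal manifold has as its holonomy algebra the complexified holonomy algebra of the cone over $K$.

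For the nearly Kähler metric on $SU(2)\times SU(2)$, the cone has holonomy $G_2$ [Bä]. Its parallel 3-form is left-invariant and descends. We obtain a compact 12-manifold with full conformal holonomy group $G_2^{\mathbb C}$.

Now take the Killing metric on a group $K$ of dimension $d\ge6$. Its curvature vanishes on $\mathfrak m=(\operatorname{ad}\mathfrak k)^\perp\subset\mathfrak{so}(d)$, so the image of the cone curvature contains $\mathfrak m$. The subalgebra generated by $\mathfrak m$ is normalised by $\mathfrak m$ and by $\operatorname{ad}\mathfrak k$. It is thus a nonzero ideal, and equals $\mathfrak{so}(d)$. By Lemma 1(b), the cone has holonomy $\mathfrak{so}(d+1)$. The holomorphic volume form descends, so the full conformal holonomy group is $SO(d+1,\mathbb C)$.

Products of $SU(2)$, $SU(3)$ and $Sp(2)$ give $d=6$ and every $d\ge8$. ∎
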